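# Height functions and the Bar-Natan homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the Lee and Bar-Natan deformations of Khovanov homology to the sphere spectrum. To a link we attach a filtered finite spectrum whose cochains form the deformed complex and whose associated graded is the Khovanov spectrum. This answers a question of Lipshitz and Sarkar and supplies the quantum filtration conjectured by Sano. The construction depends on computing relative composites of bimodules with height functions on three-colored graphs. As applications, we obtain a Bar-Natan spectral sequence for every cohomology theory and stable homotopy versions of Rasmussen's invariant.

## 1. Introduction and main results

For an integer $h$, let $A_h=\mathbb Z[x]/(x^2-hx)$ be the Frobenius algebra with
$$\Delta(1)=1\otimes x+x\otimes 1-h\,(1\otimes 1),\qquad \Delta(x)=x\otimes x .$$
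Applying $A_h$ to the cube of resolutions of an oriented link diagram $D$ gives a cochain complex $C_h(D)$, filtered by quantum degree. The complex $C_0(D)$ is Khovanov's [Kh], and it is the associated graded of all the others. The complex $C_1(D)$ is Bar-Natan's deformation [BN2, Tu]. In the basis $1,x-1$, the complex $C_2(D)$ is Lee's [Lee]. Rasmussen's slice genus bound [Ra] is read off from the filtration.

Lipshitz and Sarkar constructed finite spectra $\mathcal X^j_{Kh}(D)$ whose cohomology is Khovanov homology in quantum degree $j$ [LS1]. At the end of their ICM address they asked whether the Lee or Bar-Natan deformation also has a homotopical refinement [LS3].

The closest earlier result we know is due to Sano [Sa]. He realized the *unfiltered* complex $C_1(D)$ by a spectrum and showed that it is a wedge of spheres. He conjectured that the quantum filtration lifts as well, and that it leads to a cohomotopical refinement of Rasmussen's invariant.

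**Theorem 1.0.1** (Theorems 5.1.1 and 5.2.1, Propositions 5.1.2 and 5.3.1). *Let $D$ be a diagram of an oriented link $L$ with $\ell$ components, and let $h\in\mathbb Z$. There is a finite CW spectrum $\mathcal X_h(D)$, with an increasing filtration by subcomplexes $F_j$ for $j\equiv\ell \pmod 2$, such that:*

1. *its filtered cellular cochain complex is $C_h(D)$;*
2. *$F_j/F_{j-2}\simeq\mathcal X^j_{Kh}(D)$;*
3. *its filtered homotopy type depends only on $L$;*
4. *for $h=1$, the underlying spectrum is a wedge of $2^\ell$ spheres.*

By (1) and (4), the underlying spectrum of $\mathcal X_1(D)$ is equivalent to Sano's. The spectral sequence of the filtration gives the following.

**Corollary 1.0.2.** *For every spectrum $E$ there is a spectral sequence, natural in $E$ and invariant under isotopy of $L$, from $\bigoplus_jE^*(\mathcal X^j_{Kh}(L))$ to a sum of $2^\ell$ shifted copies of $E^*(\mathrm{pt})$. In particular, the Steenrod algebra acts on every page of the mod 2 Bar-Natan spectral sequence and commutes with its differentials.*

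Lipshitz and Sarkar refined the mod 2 Rasmussen invariant $s$ to invariants $s_+^\theta$, one for each stable mod 2 cohomology operation $\theta$ of positive degree [LS2]. A single invariant of the filtered spectrum bounds all of them.

**Theorem 1.0.3** (Theorem 5.4.2). *Stable cohomotopy and stable homotopy define concordance invariants $\bar s\le s\le s^\pi$ of knots, each bounded in absolute value by twice the slice genus. Moreover $s^\pi\ge s^\theta_+$ for every $\theta$, and $s^\pi\neq s$ in general.*

### 1.1. Outline of the proof

The edge maps of $C_0(D)$ have nonnegative entries. They can therefore be lifted to correspondences of finite sets, and this is one way to build $\mathcal X_{Kh}$ [HKK, LLS]. For $h=\pm1$ there are two difficulties:

- Some entries are negative, and the resulting cancellations must be made coherent over the whole cube.
- The cancellations must respect the filtration and reduce to the ladybug matching of [LS1] on the associated graded.

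We handle the signs by replacing sets with posets. Write $+$ for $1$ and $-$ for $x$, and order these labels by $-<+$. For $h=-1$, the transpose of the multiplication sends $(-)$ to $(+,-)+(-,+)-(-,-)$. This is the Euler characteristic of the pushout of representable presheaves
$$(+,-)\longleftarrow(-,-)\longrightarrow(-,+).$$
So each saddle determines a bimodule between posets of labelings, and hence a functor between categories of presheaves. The filtration is by full subcategories, so preserving it requires no additional data. Topological Hochschild homology then turns the categories into wedges of spheres.

It remains to compose these bimodules coherently. For this we use an idea from Chen, Malin and Salvatore's work on manifold operads [CMS, §3.3 and §4.3]. Their relative composites of bimodules are glued from pieces indexed by colored trees. They recognize the resulting posets as spheres and balls by reading the colors off a height function, an argument they attribute to Turchin and Ducoulombier.

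Here the trees become Reeb graphs of cobordisms, and the height functions become multivalued. For a connected cobordism of genus $g$, each value of the composite turns out to be contractible or a sphere $S^{g-1}$. Height functions also give a model of the composite which does not depend on the order of the saddles, and in which composition is addition of vectors. For $g=1$, the two points of $S^0$ recover the ladybug matching. This extends the description of that matching by the first cohomology of embedded tori in [HKK, LLS].

**Further questions.** We do not prove that our cobordism maps are independent of the chosen movie. We also do not treat the two-parameter deformation $x^2=hx+t$.

### 1.2. Organization of the paper

Section 2 turns cubes of bimodules into filtered spectra. Section 3 proves the combinatorial result on colored graphs. Section 4 uses it to attach a cube of bimodules to a link diagram. Section 5 deduces the main theorems.

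## 2. Bimodules and spectra

### 2.1. Khovanov spectra

Suppose $D$ has $n$ crossings, of which $n_+$ are positive and $n_-$ are negative. For $v$ in the poset $2^n=\{0<1\}^n$, let $|v|=\sum v_i$. A *generator* over $v$ is a labeling of the circles of the $v$-resolution by $\pm$. Its quantum degree is
$$q=n_+-2n_-+|v|+\#\{+\}-\#\{-\}.$$

Let $\mathcal B$ be the $(2,1)$-category of finite sets and spans. Equivalently, $\mathcal B$ consists of the categories $\mathrm{Fin}^A$ for finite sets $A$, the functors preserving finite coproducts, and the natural isomorphisms.

A *Burnside cube* is a functor $G:(2^n)^{op}\to\mathcal B$. Its *realization* is the total cofiber of the cube of spectra $K(\mathrm{Fin}^{G(v)})$, where $K$ denotes the group completion of the maximal subgroupoid. By the Barratt–Priddy–Quillen theorem, $K(\mathrm{Fin}^{A})\simeq\bigoplus_A\mathbb S$.

We use two results of Lawson, Lipshitz and Sarkar [LLS].

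**(B1)** A Burnside cube is determined up to natural isomorphism by its vertex sets, its edge spans, and the bijections attached to its squares.

**(B2)** The spectrum $\Sigma^{n_-}\mathcal X^j_{Kh}(D)$ is equivalent to the realization of the following Burnside cube, compatibly with the identifications of cohomology. The vertex sets consist of the generators of degree $j$. The edge spans consist of the nonzero entries of the edge maps of $C_0(D)$. The bijections on squares are forced, except for ladybugs.

In a *ladybug*, a circle labeled $+$ is split by either of two surgeries and is merged by the other into a circle labeled $-$. The ends of the two surgery arcs cut the initial circle into four pieces. Two of these, the *right pair*, are reached by traveling along a surgery arc and turning right. In each intermediate generator, exactly one of the two new circles is labeled $+$. Two intermediate generators are matched when these circles share a piece of the right pair.

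### 2.2. Cubes of bimodules

We regard topological categories as $\infty$-categories. Filtered spectra are indexed by a coset of $2\mathbb Z$, and $\mathrm{gr}_j=F_j/F_{j-2}$. For a spectrum $Y$, let $Y\langle j\rangle$ be the filtered spectrum which is $Y$ in degrees $\geq j$ and zero below.

**Definition 2.2.1.** A *cube of bimodules* is a topological category $\mathcal K$ with finitely many objects, a functor $\mathcal K\to2^n$, and a function $q$ from the objects to a coset of $2\mathbb Z$, subject to three conditions.

1. The fiber $P_v$ over each vertex is a poset. Each morphism space is weakly equivalent to a finite complex, possibly empty.
2. If $\mathcal K(x,y)\ne\emptyset$, then $q(x)\le q(y)$.
3. Let $\mathcal K_{uv}$ be the restriction of $\mathcal K(-,-)$ to $P_u^{op}\times P_v$. For $u<w<v$, composition induces an objectwise weak equivalence
$$\mathcal K_{uw}\circ_{P_w}\mathcal K_{wv}\longrightarrow\mathcal K_{uv}.$$
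Here the relative composite is the homotopy coend over $P_w$.

Condition (3) is the usual condition for an exponentiable fibration [AF].

A *sieve* is a full subcategory $S$ which contains the source of every morphism with target in $S$. Its complement $S^c$ is a *cosieve*. Both are cubes of bimodules, since the relative composite at $(x,y)$ only involves objects lying between $x$ and $y$. By (2), the objects with $q\le j$ form a sieve.

Let $\mathcal K_{\le v}$ be the full subcategory over the vertices $u\leq v$. For $y\in P_v$ put
$$[y]=\Sigma^\infty_+\mathcal K(-,y)\in\mathrm{Fun}(\mathcal K_{\le v}^{op},\mathrm{Sp}).$$
For a sieve $S$, let $\mathcal A^S_v$ be the thick subcategory generated by the $[y]$ with $y\in S\cap P_v$. We omit $S$ when $S=\mathcal K$. Left Kan extension identifies $\mathcal A^S_v$ with the presheaves of finite spectra on $P_v$ that vanish outside $S$.

**Lemma 2.2.2.** *For $w\le v$, restriction of presheaves carries $\mathcal A^S_v$ into $\mathcal A^S_w$.*

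*Proof.* Let $y\in S\cap P_v$. By (3), the restriction of $[y]$ to $\mathcal K_{\le w}$ is the left Kan extension of its restriction to $P_w$. The latter has finite values and vanishes outside $S$. ∎

Thus $v\mapsto\mathcal A^S_v$ is a cube of stable $\infty$-categories: it is a subfunctor of $v\mapsto\mathrm{Fun}(\mathcal K_{\le v}^{op},\mathrm{Sp})$.

Recall from [BGT, §10] that $\mathrm{THH}$ is an additive invariant of small stable $\infty$-categories, with a natural trace map from algebraic $K$-theory. Its value on finite spectra is $\mathbb S$, generated by the class of the sphere. The objects $[y]$ form a full exceptional collection, so by additivity their classes give an equivalence
$$\bigoplus_{y\in S\cap P_v}\mathbb S\ \simeq\ \mathrm{THH}(\mathcal A^S_v).\tag{2.1}$$

**Definition 2.2.3.** The filtered spectrum $X(\mathcal K)$ is defined by letting $F_jX(\mathcal K)$ be the total cofiber of the cube $v\mapsto\mathrm{THH}(\mathcal A_v^{q\le j})$.

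Filter the cube by $|v|$. By (2.1), $X(\mathcal K)$ is built from one filtered cell $\Sigma^{|v|}\mathbb S\langle q(y)\rangle$ for each $v$ and each $y\in P_v$. It is therefore a finite CW spectrum filtered by subcomplexes. Its cellular boundary is the signed sum of the edge maps on the groups $K_0(\mathcal A_v)=\mathbb Z^{P_v}$.

**Lemma 2.2.4.** *A sieve $S$ gives a cofiber sequence of filtered spectra*
$$X(S)\to X(\mathcal K)\to X(S^c),$$
*which induces the evident maps on cellular chains. In particular, $\mathrm{gr}_jX(\mathcal K)$ is the underlying spectrum of $X(\mathcal K^j)$, where $\mathcal K^j$ is the full subcategory on the objects of degree $j$.*

*Proof.* Restriction to $S$ identifies $\mathcal A^S$ with the cube of categories belonging to $S$. Restriction to $S^c$ annihilates $\mathcal A^S$ and sends the remaining representables to representables. These are maps of filtered cubes. By (2.1), they give a cofiber sequence at every vertex and in every filtration degree. ∎

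**Lemma 2.2.5.** *Suppose each $P_v$ is discrete and all morphism spaces have contractible components. Then the sets $\pi_0\mathcal K(x,y)$ form a Burnside cube, whose realization is the underlying spectrum of $X(\mathcal K)$.*

*Proof.* We may replace the morphism spaces by their sets of components. Condition (3) then says that $\coprod_{z\in P_w}\mathcal K(x,z)\times\mathcal K(z,y)\to\mathcal K(x,y)$ is a bijection.

Let $\mathcal S_v\simeq\mathrm{Fin}^{P_v}$ be the category of finite coproducts of the presheaves of sets $\mathcal K(-,y)$ on $\mathcal K_{\le v}$, for $y\in P_v$. Restriction carries $\mathcal S_v$ to $\mathcal S_w$ by the span $\mathcal K_{wv}$, and this is the Burnside cube. The functor $\Sigma^\infty_+$ and the trace give a map of cubes $K(\mathcal S_v)\to\mathrm{THH}(\mathcal A_v)$. It is an equivalence by (2.1). ∎

## 3. Combinatorics of three-colored graphs

### 3.1. Colorings and height functions

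Let $\Gamma$ be a finite connected graph without loops, in which every edge has a lower and an upper endpoint. Suppose that some of its vertices are *marked*.

**Definition 3.1.1.** A *coloring* makes each edge red, white or blue. A red edge is *owned* by its lower endpoint, a blue edge by its upper endpoint, and a white edge by neither. A coloring is *legal* if every unmarked vertex owns an edge. We order all colorings edgewise, with white below both red and blue.

A real 1-cochain $a$ colors an edge $z$ red, white or blue according as $a_z$ is positive, zero or negative. Let $\Omega$ be the open set of cochains whose coloring is legal. Let $\Omega_\sigma\subset\Omega$ consist of those whose coloring is at most $\sigma$.

**Lemma 3.1.2.** *The set $\Omega_\sigma$ is convex, and it is nonempty exactly when $\sigma$ is legal. The map $\operatorname{hocolim}_\sigma\Omega_\sigma\to\Omega$ is a weak equivalence.*

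*Proof.* Inside the closed orthant of $\sigma$, the set $\Omega_\sigma$ is cut out by one strict linear inequality for each unmarked vertex $p$. This inequality says that the sum of the $|a_z|$, over the edges owned by $p$ in $\sigma$, is positive. The first claim follows.

The sets $\Omega_\sigma$ are closed subpolyhedra covering $\Omega$, and $\Omega_\sigma\cap\Omega_\tau=\Omega_{\sigma\wedge\tau}$. Hence the diagram is Reedy cofibrant with colimit $\Omega$. ∎

The next result is our counterpart of the computation of links in [CMS, §3.3].

**Proposition 3.1.3.** *If some vertex is marked, then $\Omega$ is contractible. Otherwise $a\mapsto[a]$ is a weak equivalence $\Omega\to H^1(\Gamma;\mathbb R)\setminus0$.*

*Proof.* The map $\Omega\to H^1(\Gamma;\mathbb R)$ is the restriction of a linear surjection to an open set, so it is a microfibration. A microfibration with contractible fibers is a weak equivalence [We, Lemma 2.2]. It therefore suffices to determine the fibers.

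Fix a cochain $a$. For an endpoint $p$ of an edge $z$, put $a(p,z)=a_z$ if $p$ is the lower endpoint and $a(p,z)=-a_z$ otherwise. Then $p$ owns $z$ exactly when $a(p,z)>0$. Write $p_z$ for the other endpoint of $z$. Call $\phi:V(\Gamma)\to\mathbb R$ a *height function* for $a$ if every unmarked vertex $p$ lies on an edge $z$ with
$$a(p,z)+\phi(p)-\phi(p_z)>0 .$$
The fiber over $[a]$ is the space of height functions modulo constants.

Height functions are closed under adding constants. They are also closed under pointwise minimum: at $p$, use the edge supplied by a function which attains the minimum at $p$. If $\phi_0$ is one height function, then
$$(\phi,t)\longmapsto\min\big(\phi+tR,\ \phi_0+(1-t)R\big),\qquad R=\|\phi-\phi_0\|_\infty,$$
contracts the space of height functions to $\phi_0$. This is the usual contraction of a tropically convex set [DS]. So every nonempty fiber is contractible.

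If some vertex is marked, then a large multiple of the distance to the marked set is a height function. All fibers are then nonempty.

Suppose no vertex is marked. The fiber over $0$ is empty, since for $a=0$ the condition fails at a minimum of $\phi$. Represent a nonzero class by its harmonic cochain $a$, so that $\sum_za(p,z)=0$ for every $p$. Let $V_0$ be the set of endpoints of edges with $a_z\ne0$. Each vertex of $V_0$ owns such an edge. It follows that the distance to $V_0$ is a height function. ∎

## 4. Bimodules associated to link diagrams

### 4.1. A quadratic form

The crossings cut the projection of $D$ into *segments*. A circle without crossings counts as one segment. At each crossing, number the four half-segments $1,2,3,4$ clockwise, so that the 0-resolution joins 1 to 2 and 3 to 4.

Let $W$ be the space of real functions $\alpha$ on the set of segments such that $\alpha_1+\alpha_3=\alpha_2+\alpha_4$ at every crossing. At the $i$th crossing put
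$$s_i(\alpha)=\alpha_2-\alpha_1,\qquad t_i(\alpha)=\alpha_2-\alpha_3,$$
and define
$$Q(\alpha)=\sum_is_i(\alpha)\,t_i(\alpha).$$
The other permitted numbering negates both $s_i$ and $t_i$, so $Q$ is well defined. For $u\le v$ let
$$W_{uv}=\{\alpha\in W:\ s_i(\alpha)=0\text{ if }v_i=0,\ \ t_i(\alpha)=0\text{ if }u_i=1\}.$$
The space $W_{vv}$ has as a basis the indicator functions $1_z$ of the circles $z$ of $v$, and $Q$ vanishes on it. For $u\le w\le v$ we have
$$W_{uw}+W_{wv}\subset W_{uv},\qquad W_{uw}\cap W_{wv}=W_{ww}.$$

Resolve only the crossings with $u_i=v_i$. We call the connected components of the resulting projection the *blocks* of $(u,v)$. They correspond to the components of the saddle cobordism between the two resolutions. We have $W_{uv}=\bigoplus_cW_c$, where $W_c$ consists of the functions in $W_{uv}$ supported on the block $c$.

The set $\partial c$ of *ends* of $c$ is the disjoint union of its circles in $u$, the *lower* ends, and its circles in $v$, the *upper* ends. If $c$ has $k$ crossings, then the genus $g$ of the corresponding surface satisfies
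$$k=2g-2+|\partial c|.\tag{4.1}$$
A function $\phi:\partial c\to\mathbb R$ determines
$$d\phi=\sum_{z\text{ upper}}\phi(z)1_z-\sum_{z\text{ lower}}\phi(z)1_z\in W_c .$$
We call such elements *exact*. Since $c$ is connected, $d\phi$ determines $\phi$ up to a constant. Let $H_c$ be the quotient of $W_c$ by the exact elements.

**Lemma 4.1.1.**

1. *If $\alpha\in W_{uw}$ and $\beta\in W_{wv}$, then $Q(\alpha+\beta)=Q(\alpha)+Q(\beta)$.*
2. *The summands $W_c$ of $W_{uv}$ are orthogonal for $Q$. The space $H_c$ has dimension $2g$, and $Q$ induces on it a nondegenerate form of signature $(g,g)$.*

*Proof.* Consider a connected projection with $k\geq1$ crossings, and color its $k+2$ regions black and white. Orient the segments as the boundary of the black regions. Then $W$ is the space of 1-cycles, so it has dimension $k+1$. Each $\alpha\in W$ comes from a function $f$ on the regions, by the rule
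$$\alpha(e)=f(\text{black side of }e)-f(\text{white side of }e).$$

At each crossing, choose a direction from one black corner to the other. Turn it a quarter turn clockwise to obtain a direction between the white corners. Let $b_i(\alpha)$ and $b_i^*(\alpha)$ be the increments of $f$ in these two directions.

As $\alpha$ varies, $b$ and $b^*$ range independently over the cut spaces $B$ and $B^*$ of the two Tait graphs. By planar duality, $B$ and $B^*$ are orthogonal complements in $\mathbb R^k$. Put $\epsilon_i=1$ if the corner between half-segments 1 and 2 is white, and $\epsilon_i=-1$ otherwise. With suitable choices of directions,
$$(s_i,t_i)=(b_i,b_i^*)\ \text{ if }\epsilon_i=1,\qquad(s_i,t_i)=(b_i^*,-b_i)\ \text{ if }\epsilon_i=-1 .$$
In particular $Q=\langle\epsilon b,b^*\rangle$, where $\epsilon$ acts diagonally.

(1) We may treat the components of the projection separately. For each $i$, either $s_i(\alpha)$ or $t_i(\beta)$ vanishes. Using this fact in both of the first two equalities gives
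$$Q(\alpha+\beta)-Q(\alpha)-Q(\beta)=\sum_is_i(\beta)t_i(\alpha)=\langle b(\beta),b^*(\alpha)\rangle-\langle b^*(\beta),b(\alpha)\rangle=0 .$$

(2) A resolved crossing contributes nothing to $Q$ on $W_{uv}$, and an unresolved crossing belongs to a single block. This gives orthogonality.

If $c$ has no crossings, then $H_c=0$. Otherwise regard $c$ as a connected projection. By (4.1), $\dim H_c=(k+1)-(|\partial c|-1)=2g$. The exact elements lie in the radical of $Q$, by (1) with $w=u$ and with $w=v$.

Conversely, suppose $\alpha$ is in the radical. Then $\epsilon b\in B$ and $\epsilon b^*\in B^*$. So the components $b_\pm$ and $b^*_\pm$ in the eigenspaces of $\epsilon$ lie in $B$ and $B^*$ respectively. Choose $\alpha'$ with coordinates $(b_-,b^*_+)$. All $s_i$ vanish on $\alpha'$, and all $t_i$ vanish on $\alpha-\alpha'$. Hence $\alpha$ is exact.

Finally, the subspaces $\{b=0\}$ and $\{b^*=0\}$ are isotropic and span $W_c$. So the signature on $H_c$ is $(g,g)$. ∎

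### 4.2. The category of a diagram

**Definition 4.2.1.** For a block $c$ and a subset $\Lambda\subset\partial c$, let $M(c,\Lambda)$ be the space of $\alpha\in W_c$ such that

- $Q(\alpha)\ge0$, and
- if $\alpha=d\phi$, then $\phi$ attains its minimum only at ends in $\Lambda$.

Let $x$ and $y$ be generators over $u<v$. An end is an *exit* if it is a lower end labeled $-$ by $x$, or an upper end labeled $+$ by $y$. Let $\Lambda_c$ be the set of exits of $c$, and put
$$\mathcal K_D(x,y)=\prod_cM(c,\Lambda_c)\subset W_{uv}.$$
Over a single vertex, put $\mathcal K_D(x,y)=\{0\}$ if $x\le y$ in the product order on labelings. All other morphism spaces are empty.

**Lemma 4.2.2.** *Addition in $W$ makes $\mathcal K_D$ a topological category.*

*Proof.* We need only check that a sum of composable morphisms is a morphism. Composing with a morphism over a single vertex enlarges the sets of exits, so this case is clear.

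Let $\alpha:x\to x'$ and $\beta:x'\to y$ lie over $u<w<v$. Restrict them to one block $c$ of $(u,v)$. By Lemma 4.1.1, $Q(\alpha+\beta)\ge0$.

Suppose that $\alpha+\beta=d\phi$. Write $d\phi=\phi_v-\phi_u$, where $\phi_u\in W_{uu}$ and $\phi_v\in W_{vv}$ record the values of $\phi$ on the lower and upper ends. Then
$$\phi_u+\alpha=\phi_v-\beta\in W_{uw}\cap W_{wv}=W_{ww}.$$
This extends $\phi$ to the circles of $w$ in $c$. With this extension, $\alpha$ and $\beta$ equal $d\phi$ on each of their blocks.

Consider the minimum of the extended function. A circle at which it is attained must be an exit of every block of $(u,w)$ or $(w,v)$ of which it is an end. But a circle of $w$ is an exit of exactly one of its two adjacent blocks. So the minimum is attained only at ends of $c$, and only at exits. ∎

For each block, choose a maximal positive definite subspace $H_c^+\subset H_c$. Let $\pi:W_c\to H^+_c$ be the quotient map followed by $Q$-orthogonal projection.

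**Lemma 4.2.3.** *If $\Lambda\ne\emptyset$, then $M(c,\Lambda)$ is contractible. The map $\pi$ induces a homotopy equivalence*
$$M(c,\emptyset)\to H_c^+\setminus0\simeq S^{g-1},$$
*where $S^{-1}=\emptyset$.*

*Proof.* Suppose $\Lambda\neq\emptyset$, and let $\phi_0$ be $-1$ on $\Lambda$ and $0$ elsewhere. We claim that $M(c,\Lambda)$ is star-shaped about $d\phi_0$. Along the line $(1-t)\alpha+t\,d\phi_0$, the form $Q$ is multiplied by $(1-t)^2$. A nonexact $\alpha$ stays nonexact for $t<1$. For $\alpha=d\phi$, the inequality $\min_\Lambda\phi<\min_{\partial c\setminus\Lambda}\phi$ is preserved. This proves the claim.

The space $M(c,\emptyset)$ is the preimage in $W_c$ of $\{Q\ge0\}\setminus0\subset H_c$. Scaling down the negative definite component deforms the latter onto $H_c^+\setminus0$. ∎

### 4.3. Composition of the bimodules

**Theorem 4.3.1.** *The category $\mathcal K_D$, with the quantum degree $q$, is a cube of bimodules.*

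*Proof.* Condition (1) follows from Lemma 4.2.3. For $x,y$ over $u<v$, formula (4.1) gives
$$q(y)-q(x)=2\sum_c\big(g(c)+|\Lambda_c|-1\big).\tag{4.2}$$
A term is negative only if $g(c)=0$ and $\Lambda_c=\emptyset$, and in that case $M(c,\Lambda_c)$ is empty. Together with the evident case $u=v$, this proves (2).

For (3), take a maximal chain $u=u_0<\dots<u_m=v$. We will show that
$$\mathcal K_{u_0u_1}\circ_{P_{u_1}}\cdots\circ_{P_{u_{m-1}}}\mathcal K_{u_{m-1}u_m}\longrightarrow\mathcal K_{uv}\tag{4.3}$$
is an equivalence at each pair $(x,y)$. Condition (3) then follows by choosing a chain through $w$ and using two-out-of-three.

**Step 1: the composite is indexed by colorings.** Let $\Gamma$ be the following graph. Its vertices are the blocks of the pairs $(u_{i-1},u_i)$, all of which have genus zero. Its edges are the circles of $u_1,\dots,u_{m-1}$, each joining the block below it to the block above it.

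Both sides of (4.3) are products over the blocks of $(u,v)$, so we restrict to one block $c$. Then $\Gamma$ is connected, and it has first Betti number $g=g(c)$ by (4.1). Mark the vertices which have an end in $\Lambda_c$.

Let $T$ be a functor on $\{-<+\}^{op}\times\{-<+\}$. Its homotopy coend is the homotopy pushout of
$$T(-,-)\longleftarrow T(+,-)\longrightarrow T(+,+).$$
Apply this to each edge of $\Gamma$. In the three terms, the circle is respectively an exit of the block above, of neither block, and of the block below. These are the colors blue, white and red. So the source of (4.3) is
$$\operatorname*{hocolim}_\sigma\prod_{p\in V(\Gamma)}M(p,\Lambda_p(\sigma)),$$
where $\Lambda_p(\sigma)$ consists of the edges owned by $p$ and the ends of $p$ in $\Lambda_c$. The map (4.3) is induced by addition.

**Step 2: comparison with cochains.** For $a\in\Omega$, define $\phi_p:\partial p\to\mathbb R$ to be $-|a_z|$ on an edge $z$ owned by $p$, to be $-1$ on an end in $\Lambda_c$, and to be $0$ elsewhere. Then $a\mapsto(d\phi_p)_p$ gives continuous maps
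$$\Omega_\sigma\longrightarrow\prod_pM(p,\Lambda_p(\sigma)),$$
natural in $\sigma$. Both sides are contractible if $\sigma$ is legal, and both are empty otherwise. By Lemma 3.1.2, it remains to show that
$$\Phi:\Omega\to M(c,\Lambda_c),\qquad\Phi(a)=\sum_pd\phi_p,$$
is an equivalence. If $\Lambda_c\ne\emptyset$, then both spaces are contractible, by Proposition 3.1.3 and Lemma 4.2.3.

**Step 3: the case without exits.** Put $\lambda(a)=\sum_za_z1_z$. When $\Lambda_c=\emptyset$, we have $\Phi=-\lambda$ on $\Omega$. The map $\lambda$ takes coboundaries to exact elements, because $d$ vanishes on the constant functions of each block $p$. It therefore induces $\bar\lambda:H^1(\Gamma;\mathbb R)\to H_c$.

We claim that $\bar\lambda$ is injective. Write $\lambda(a)=\lambda_1+\dots+\lambda_{m-1}$, where $\lambda_i\in W_{u_iu_i}$ is the contribution of the circles of $u_i$. Suppose that $\lambda(a)=\phi_v-\phi_u$ with $\phi_u\in W_{uu}$ and $\phi_v\in W_{vv}$. For $1\le i\le m$, the function
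$$\psi_i=\phi_u+\sum_{j<i}\lambda_j=\phi_v-\sum_{j\ge i}\lambda_j$$
lies in $W_{uu_{i-1}}\cap W_{u_iv}=W_{u_{i-1}u_{i-1}}\cap W_{u_iu_i}$. So it is constant on each block of $(u_{i-1},u_i)$. Together the $\psi_i$ form a function on $V(\Gamma)$ with coboundary $a$, which proves the claim.

By Lemma 4.1.1(1), $Q$ vanishes on the image of $\lambda$. An isotropic subspace of $H_c$ projects injectively to $H_c^+$. Both $H^1(\Gamma;\mathbb R)$ and $H_c^+$ have dimension $g$, so $\pi\lambda$ induces a linear isomorphism between them. By Proposition 3.1.3, $\pi\Phi:\Omega\to H_c^+\setminus0$ is an equivalence. By Lemma 4.2.3, so is $\Phi$. ∎

## 5. Constructing the Bar-Natan homotopy type

Put $\mathcal X(D)=\Sigma^{-n_-}X(\mathcal K_D)$.

### 5.1. Cells and associated graded

**Theorem 5.1.1.** *For suitable orientations of the cells, the filtered cochain complex of $\mathcal X(D)$ is $C_1(D)$. Moreover $\mathrm{gr}_j\mathcal X(D)\simeq\mathcal X^j_{Kh}(D)$.*

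*Proof.* Let $u<v$ be an edge of the cube. The space $\mathcal K_D(x,y)$ is contractible if every block has an exit, and it is empty otherwise. So the functor $\mathcal A_v\to\mathcal A_u$ is the identity on the circles away from the saddle. At the saddle it is one of the following.

- If $v$ has two circles there, then $[\varepsilon,\varepsilon']\mapsto[\max(\varepsilon,\varepsilon')]$.
- If $v$ has one circle there, then $[+]\mapsto[+,+]$ and $[-]\mapsto[+,-]\sqcup_{[-,-]}[-,+]$.

On $K_0$, these are the transposes of the comultiplication and multiplication of $A_{-1}$. Reorienting each cell by $(-1)^{\lfloor q/2\rfloor}$ changes $C_{-1}(D)$ into $C_1(D)$.

By Lemma 2.2.4, the associated graded is computed by the subcategories $\mathcal K_D^j$. Their fibers are discrete. By (4.2), each block contributing to a nonempty morphism space has either genus zero and one exit, or genus one and no exit. The corresponding factor is contractible in the first case and equivalent to $S^0$ in the second.

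Hence Lemma 2.2.5 applies. It gives a Burnside cube with the vertex sets and edge spans of (B2). By (B1), we need only check the ladybugs.

The block $c$ of a ladybug consists of two crossings joined by four segments. Consider an intermediate generator with circles $z$ and $z'$, labeled $+$ and $-$ respectively. We may take the morphism into it to be $-1_z$ and the morphism out of it to be $1_{z'}$. Since $1_z+1_{z'}$ is exact, the composite has class $-2[1_z]\in H_c$.

Let $\zeta$ be the circle labeled $+$ in a generator over the other intermediate vertex. The classes $[1_z]$ and $[1_\zeta]$ are isotropic in the hyperbolic plane $H_c$. They lie in the same component of $\{Q\ge0\}\setminus0$ if $Q(1_z+1_\zeta)>0$, and in different components if $Q(1_z+1_\zeta)<0$.

The circles $z$ and $\zeta$ share exactly one segment $e$. The function $1_z+1_\zeta$ is $2$ on $e$, is $1$ on the two neighboring segments, and is $0$ on the opposite one. At either crossing, $s_it_i$ is therefore $1$ if $e$ has an even number there, and $-1$ if it has an odd number. With our clockwise numbering, the even half-segments are exactly those of the right pair. So the two generators are matched precisely as in (B2). ∎

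**Proposition 5.1.2.** *The underlying spectrum of $\mathcal X(D)$ is a wedge of $2^\ell$ spheres.*

*Proof.* For a single circle, put $Y_0=[+]$ and $Y_1=\mathrm{cofib}([-]\to[+])$. The first saddle functor above annihilates $Y_0\boxtimes Y_1$ and $Y_1\boxtimes Y_0$, and it sends $Y_i\boxtimes Y_i$ to $\Sigma^iY_i$. The second sends $Y_i$ to $Y_i\boxtimes Y_i$.

Let $\kappa$ be a function from the segments to $\{0,1\}$. If $\kappa$ is constant on each circle $z$ of $v$, let $\mathcal A_v(\kappa)\subset\mathcal A_v$ be the thick subcategory generated by $\boxtimes_zY_{\kappa(z)}$. This object has endomorphism spectrum $\mathbb S$. For all other $v$, let $\mathcal A_v(\kappa)=0$.

The formulas above show that $\mathcal A(\kappa)$ is a subfunctor of $\mathcal A$. The map of cubes
$$\bigoplus_\kappa\mathrm{THH}(\mathcal A_v(\kappa))\longrightarrow\mathrm{THH}(\mathcal A_v)$$
is an equivalence: both sides are sums of copies of $\mathbb S$, and the map takes a basis of $\pi_0$ to a basis.

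Each nonzero summand is supported on a face of the cube, and its edge maps there have degree $\pm1$. Its total cofiber is a sphere if that face is a vertex, and is zero otherwise. The face is a vertex exactly when $\kappa$ takes different values on opposite half-segments at every crossing. By comparison with the checkerboard orientation, such $\kappa$ correspond to the $2^\ell$ orientations of the link, as in [Lee]. ∎

### 5.2. Reidemeister moves

**Theorem 5.2.1.** *The filtered homotopy type of $\mathcal X(D)$ is a link invariant.*

*Proof.* We use the cancellation method of [BN1] and [LS1, §6]. We name a set of generators by its resolution of the crossings in a small disc. If that resolution has a closed circle inside the disc, a subscript records its label.

Call a pair of such sets, joined by an edge of the cube, *cancelling* in the following two cases:

- the edge merges a closed circle labeled $+$ into another circle;
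- the edge splits off a closed circle labeled $-$.

The complex which a cancelling pair spans in $C_0(D)$ is the cone of an isomorphism.

Suppose a cancelling pair is a sieve or a cosieve in what remains of $\mathcal K_D$. Its filtered spectrum has acyclic finite graded pieces, so it is zero. By Lemma 2.2.4, deleting the pair preserves the filtered homotopy type.

The sieve and cosieve conditions below all follow from two facts. Morphisms never decrease the vertex of the cube. They also never change the label of a circle from $+$ to $-$ unless a crossing on that circle changes.

*First move.* If the small circle lies in the 0-resolution, delete the cosieve $\{0_+,1\}$, leaving $0_-$. Otherwise delete the sieve $\{0,1_-\}$, leaving $1_+$.

*Second move.* Number the crossings so that the small circle lies in the resolution $10$. Delete the cosieve $\{10_+,11\}$ and then the sieve $\{00,10_-\}$, leaving $01$.

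*Third move.* Given the second move, it suffices to compare the tangles $\sigma_1\sigma_2\sigma_1\sigma_2^{-1}$ and $\sigma_2\sigma_1$, with arbitrary orientations. The identity tangle is the 0-resolution of $\sigma_i$ and the 1-resolution of $\sigma_i^{-1}$. One closed circle occurs in the resolutions $101{*}$ and another in the resolutions ${*}100$. There are no others. Delete, in order, the cosieves
$$\{1011_+,1111\},\quad\{1010_+,1110\},\quad\{1100_+,1101\},\quad\{1001,1011_-\},$$
and then the sieves
$$\{0000,0100_-\},\quad\{1000,1100_-\},\quad\{0010,1010_-\},\quad\{0100_+,0110\}.$$
This leaves the face $0{*}{*}1$, which is the tangle $\sigma_2\sigma_1$.

Let $D'$ be the simplified diagram. The spaces $M(c,\Lambda)$ depend only on the block $c$ and its exits. So for the second and third moves, the remaining category is $\mathcal K_{D'}$, placed on a face of the cube. For the first move there is an extra circle with a fixed label. It contributes a contractible factor to the morphism spaces, and forgetting this factor is an equivalence to $\mathcal K_{D'}$. In each case, the changes in $n_\pm$ cancel the resulting suspension and shift of quantum degree. ∎

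### 5.3. The other deformations

**Proposition 5.3.1.** *For each $h\in\mathbb Z$ there is an exact endofunctor $R_h$ of filtered spectra such that $\mathcal X_h(D)=R_h\mathcal X(D)$ satisfies (1)–(3) of Theorem 1.0.1. Moreover $\mathcal X_1(D)\simeq\mathcal X(D)$.*

*Proof.* Define $R_hX$ to be the cofiber of
$$\iota-h\tau:\ \bigoplus_j(F_{j-2}X)\langle j\rangle\longrightarrow\bigoplus_j(F_jX)\langle j\rangle .$$
Here $\iota$ is induced by the maps $F_{j-2}X\to F_jX$, and $\tau:Y\langle j\rangle\to Y\langle j-2\rangle$ is the canonical map. For $h=1$ this is the standard presentation of $X$. Since $\tau$ vanishes on the associated graded, $\mathrm{gr}\,R_hX\simeq\mathrm{gr}\,X$.

For $X=\mathbb S\langle i\rangle$, the cofiber has a generator $g_j$ for each $j\ge i$ and a relation $g_j=h\tau g_{j-2}$ for each $j>i$. So $R_h\mathbb S\langle i\rangle\simeq\mathbb S\langle i\rangle$, and $R_h$ sends $\tau$ to $h\tau$.

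Hence $R_h$ preserves cells, and it multiplies by $h$ the incidence numbers between cells whose quantum degrees differ by two. This changes $C_1(D)$ into $C_h(D)$. Invariance follows because $R_h$ is a functor. ∎

This completes the proof of Theorem 1.0.1.

### 5.4. Applications to the slice genus

**Proposition 5.4.1.** *A movie for an oriented cobordism $\Sigma$ from $L_0$ to $L_1$ gives a map $\mathcal X(L_1)\to\mathcal X(L_0)$ which carries $F_j$ to $F_{j-\chi(\Sigma)}$. If $\Sigma$ is a connected cobordism between knots, this map is an equivalence of underlying spectra.*

*Proof.* For Reidemeister moves we use Theorem 5.2.1. For a death or a birth we use the two maps of Lemma 2.2.4, applied to the sieve on which the extra circle is labeled $-$. For a saddle we insert an extra crossing and take the map between the two corresponding faces of the larger cube. The last three maps have the stated filtration degrees, and up to sign they induce the usual maps on $C_1$.

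For the second claim we follow [Ra, §4]. In the basis $x,x-1$ of $A_1$, the cohomology of $C_1(D)$ is free, with one canonical generator for each orientation of the link. Each generator spans a joint eigenspace for multiplication by $x$ at a set of points, one on each link component.

Our Reidemeister maps commute with these operators when the points lie outside the disc of the move. So they send each generator to the corresponding generator, up to sign. The maps for births, deaths and saddles have entry $\pm1$ between compatible orientations and $0$ otherwise.

An entry of the composite is therefore a signed count of the orientations of $\Sigma$ with prescribed boundary values. If $\Sigma$ is a connected cobordism between knots, the composite is a signed permutation matrix. A map of finite spectra which is an isomorphism on integral cohomology is an equivalence. ∎

For a knot $K$, write $\mathcal X=\mathcal X(K)$ and define
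$$s^\pi(K)=1+\min\{j:\ \pi_0(F_j\mathcal X)\to H_0(\mathcal X;\mathbb F_2)\text{ is nonzero}\},$$
$$\bar s(K)=1+\max\{j:\ \pi^0(\mathcal X/F_{j-2}\mathcal X)\to H^0(\mathcal X;\mathbb F_2)\text{ is onto}\}.$$
Both are finite, since $\mathcal X\simeq\mathbb S\vee\mathbb S$. Replacing $\pi_0$ or $\pi^0$ by mod 2 homology or cohomology gives $s(K)$ in either formula. Hence $\bar s\le s\le s^\pi$.

We recall the invariants of [LS2], using coefficients in $\mathbb F_2$. An odd integer $j$ is *$\theta$-full* if every class in $H^0(\mathcal X)$ lifts to a class in $H^0(\mathcal X/F_{j-2}\mathcal X)$ whose restriction to $\mathcal X^j_{Kh}$ lies in the image of $\theta$. Then
$$s^\theta_+(K)=3+\max\{j:\ j\text{ is }\theta\text{-full}\}.$$

**Theorem 5.4.2.** *Both $s^\pi$ and $\bar s$ vanish on the unknot, and both change by at most $2g$ under a connected cobordism of genus $g$. Moreover $s^\pi\ge s^\theta_+$ for every stable mod 2 operation $\theta$ of positive degree, and $s^\pi\ne s$ in general.*

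*Proof.* For the unknot, $\mathcal X=\mathbb S\langle-1\rangle\vee\mathbb S\langle1\rangle$, so both invariants are zero.

By Proposition 5.4.1, a connected cobordism of genus $g$ gives an equivalence $\mathcal X(K_1)\to\mathcal X(K_0)$ which carries $F_j$ to $F_{j+2g}$. Hence
$$s^\pi(K_0)\le s^\pi(K_1)+2g,\qquad\bar s(K_0)\le\bar s(K_1)+2g.$$
Reversing the cobordism gives the opposite bounds.

Let $j$ be $\theta$-full, and let $f:\mathbb S\to F_j\mathcal X$ be any map. Write $\bar f:\mathbb S\to\mathcal X^j_{Kh}$ for its composite with the quotient map. The value on $f$ of any class in $H^0(\mathcal X)$ has the form $\bar f^*\theta(a)=\theta(\bar f^*a)$. This is zero, because $a$ has negative degree. So $s^\pi(K)\ge j+3$, and therefore $s^\pi\geq s_+^\theta$.

Finally, Lipshitz and Sarkar computed that $s=0$ and $s_+^{Sq^2}=2$ for a suitable chirality of the knot $9_{42}$ [LS2]. For this knot, $s^\pi\ge2>s$. ∎
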